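\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
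\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}

\title[Proper additive actions on affine four-space]{Proper additive group actions on affine four-space\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of S. Kaliman, free actions of the additive group on $\C^3$ are translations. In dimension four this fails for free actions, and in dimension five it fails even for proper ones. We treat the remaining case, and show that over any field every free and proper action of the additive group on $\A^4$ is equivariantly trivial. Over an algebraically closed field, the same holds for every smooth factorial affine fourfold which has vanishing third Betti number and is not semi-rigid. We first prove an extension theorem for maps from punctured surfaces to the quotient space. We use it to fibre the quotient by affine lines, and then show that this fibration is an affine morphism by counting the components of its fibres. We also give examples which show the role of the assumptions.
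\end{abstract}
\maketitle

\section{Introduction}
Let the additive group $\Ga$ act on an affine variety $X$. The simplest free actions are those for which $X$ is a product $Y\times\A^1$ and the group translates the second factor. One would like to know when the geometry of $X$ leaves no room for other free actions. For affine three-space, this was settled by Shulim Kaliman in 2004.

\begin{thm}[{\cite{Kal04}}]\label{kaliman}
Every algebraic action of $\Ga$ on $\C^3$ without fixed points is a translation in a suitable system of polynomial coordinates.
\end{thm}

The case of the plane is due to Rentschler \cite{Ren}. Kaliman and Saveliev \cite{KS} obtained a version of Theorem \ref{kaliman} for smooth contractible affine threefolds.
\medskip

This paper is about dimension four, where several notions have to be kept apart.

\begin{defn}\label{def:proper}
Let $\Ga$ act on an affine variety $X$ over a field $k$. The action is \textbf{free} if the morphism
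\[
\Ga\times X\longrightarrow X\times X,\qquad (c,x)\longmapsto (x,c\cdot x)
\]
is a monomorphism, and \textbf{proper} if this morphism is a closed immersion. In particular, proper actions are free by definition; in characteristic zero it would be equivalent to ask only that the morphism be proper. The action is \textbf{trivial} if $X$ is equivariantly isomorphic to $Y\times\Ga$, with $\Ga$ acting by translations on the second factor. To avoid confusion, we call an action \textbf{nonzero} if it moves some point. An action on $\A^n$ is a \textbf{translation} if it is trivial with $Y\simeq\A^{n-1}$.
\end{defn}

Winkelmann \cite{Win} constructed a free action on $\C^4$ which is not proper, and a proper action on $\C^5$ which is not trivial. Deveney and Finston \cite{DF95} found a proper action on $\C^5$ which is not even Zariski-locally trivial. This leaves the question whether proper actions on $\A^4$ are trivial, or at least Zariski-locally trivial; see the introductions of \cite{DuF} and \cite{DFJ}. The quotient of a proper action is a priori only an algebraic space, and the problem is to show that it is affine.
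\medskip

Several cases are known in characteristic zero. Deveney, Finston and van Rossum \cite{DFvR} proved that locally trivial triangular actions on $\C^4$ are translations, and \cite{DF07} gives a criterion for other locally trivial actions. Dubouloz and Finston \cite{DuF} treated proper twin-triangular actions, and Dubouloz, Finston and Jaradat \cite{DFJ} treated all proper triangular actions. Kaliman \cite{Kal18} then showed that every proper action on $\C^4$ which preserves a coordinate is a translation. An invariant coordinate turns the action into a family of actions on $\A^3$, and one studies the resulting family of planes. For instance, \cite{DFJ} concludes with Sathaye's theorem on $\A^2$-fibrations \cite{Sat}. There is no such family for a general action, and Sathaye's theorem is false in positive characteristic \cite{Asa}. Our main result needs neither an invariant coordinate nor an assumption on the field.

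\begin{thm}\label{mainthm}
Let $k$ be any field. Then every proper action of $\Ga$ on $\A^4_k$ is trivial.
\end{thm}

In positive characteristic one cannot replace ``trivial'' by ``a translation'' (see \ref{translations}). In characteristic zero, Theorem \ref{mainthm} makes that stronger statement equivalent to the cancellation problem for $\A^3$, which we do not address.

The proof uses little about affine space. Recall that an affine variety is \emph{semi-rigid} if all nonzero actions of $\Ga$ on it have the same ring of invariants.

\begin{thm}\label{generalthm}
Let $k$ be an algebraically closed field and let $\ell\neq\chr k$ be a prime. Let $X$ be a smooth affine fourfold over $k$ such that $\OO(X)$ is factorial and $H^3_{\text{\rm\'et}}(X,\Ql)=0$. If $X$ is not semi-rigid, then every proper action of $\Ga$ on $X$ is trivial.
\end{thm}

We now sketch the argument. Let $Y=X/\Ga$. The first step is an extension theorem for maps from punctured surfaces to $Y$ (Theorem \ref{hartogs}). If such a map did not extend, the link of the puncture would be detected by a class in $H^3(Y)$. Conditions of this kind are known as superheight conditions \cite{Bre}. They do not by themselves imply affineness, as Neeman's quasi-affine Stein threefold shows \cite{Nee}.

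Next, we take a second action on $X$ and pass to its limit far out along the orbits of the first. This is the homogenization of Derksen, Hadas and Makar-Limanov \cite{DHM}. When $X=Y\times\A^1$, it is the standard way to produce an action on $Y$, cf.\ \cite{CML}. For a nontrivial torsor the limit need not descend, and we use the extension theorem to show that here it does (Proposition \ref{action}). We obtain a morphism $\phi\colon Y\to Z$ to an affine surface, with general fibre $\A^1$.
\medskip

It remains to prove that $\phi$ is affine. Artin's vanishing theorem shows that $H^3$ vanishes on the tube around each fibre. As a consequence, the fibre has more components than there are independent vertical divisors in the tube (Proposition \ref{count}). This refines the use of a small three-sphere in Bonnet's proof that quotient maps of $\C^3$ are surjective \cite{Bon}. The surplus gives a function whose zero set is finite over the base, and this function makes $Y$ \'etale-locally finite over $Z\times\A^1$ (Section \ref{proofmain}). The examples are collected in Section \ref{examples}.
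\medskip

We use the second action only to construct $\phi$, and we do not know whether it can be avoided.

\begin{question}
Does Theorem \ref{generalthm} remain true when $X$ is semi-rigid?
\end{question}

\section{Preliminaries}
\subsection{Notation}
Unless stated otherwise, $k$ is algebraically closed, of any characteristic. A \emph{space} is an integral separated algebraic space of finite type over $k$, and a \emph{variety} is a space which is a scheme. For $g\in\OO(Y)$ we write $Y_g$ for the locus where $g\neq0$.

Let $\psi\colon Y\to W$ be a birational morphism from a space to a normal variety. By Zariski's Main Theorem, $\psi$ identifies its quasi-finite locus with an open subset of $W$, and is an isomorphism over this subset. Every other closed point of $Y$ lies on a curve contracted by $\psi$.

\subsection{Cohomology}\label{cohomology}
We write $H^i(-)$ for \'etale cohomology with coefficients in $\Ql$, and we omit Tate twists. For the formalism on algebraic spaces, see \cite{LO}. If $Y$ is a smooth space of dimension three and $E\subset Y$ is closed, then $H^i_E(Y)$ is dual to $H^{6-i}_c(E)$. In particular, if $E$ is a union of $n$ irreducible curves, then
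\begin{equation}\label{eq:curves}
H^4_E(Y)=\Ql^{\,n}.
\end{equation}
The $n$ coordinates of a class are obtained by restricting it to surfaces transversal to the curves at general points.

We use Artin's vanishing theorem \cite[Exp.\ XIV]{SGA4} in two forms. If $\mathcal F$ is a constructible sheaf on an affine variety $Z$, then $H^i(Z,\mathcal F)=0$ for $i>\dim\Supp\mathcal F$. If $\phi$ is an affine morphism from a variety of dimension $n$, then $\dim\Supp R^i\phi_*\Ql\leq n-i$.

\subsection{Two theorems on surfaces}\label{surfaces}
Both of the following can be found in \cite[Chapter V]{Nag}, and hold over any field.
\begin{enumerate}
\item (Zariski \cite{Zar}) If $A$ is a finitely generated normal domain and $K\subset\Frac A$ is a subfield of transcendence degree at most two over the ground field, then $K\cap A$ is finitely generated.
\item (Nagata) The complement of a closed subset of pure dimension one in a normal affine surface is affine.
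\end{enumerate}

\subsection{Actions and their quotients}\label{actions}
An action of $\Ga$ on a $k$-domain $A$, not necessarily finitely generated, is a homomorphism of $k$-algebras $\varepsilon\colon A\to A[s]$, $\varepsilon(a)=\sum_j\varepsilon_j(a)s^j$, such that $\varepsilon_0=\mathrm{id}$ and
\begin{equation}\label{eq:grouplaw}
\varepsilon(a)(s+s')=\sum_j\varepsilon(\varepsilon_j(a))(s)\,s'^j .
\end{equation}
The ring of invariants $A^\varepsilon$ is algebraically closed in $A$. It is also \emph{factorially closed}: it contains all factors of its nonzero elements. Hence it is factorial if $A$ is. If the action is nonzero, there are $0\neq h\in A^\varepsilon$ and $t\in A$ such that $A_h$ is the polynomial ring $A^\varepsilon_h[t]$. See \cite{CML} for these facts in arbitrary characteristic.

For a proper action on a smooth affine variety $X$, the quotient $Y$ is a smooth space and $q\colon X\to Y$ is a $\Ga$-torsor, locally trivial in the \'etale topology. A $\Ga$-torsor over an affine scheme has a section. Thus the action is trivial as soon as $Y$ is affine.
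\medskip

From now on until the proof of Theorem \ref{generalthm} is complete, $X$ satisfies the assumptions of that theorem and carries a fixed proper action with quotient $q\colon X\to Y$. We put $A=\OO(X)$ and $B=\OO(Y)=A^{\Ga}$. We do not know yet that $B$ is finitely generated.

\begin{prop}\label{quotient}
The threefold $Y$ has the following properties.
\begin{enumerate}
\item $H^3(Y)=H^5(Y)=0$, and $Y$ contains no complete curve.
\item Every prime divisor on $Y$ is the divisor of a prime element of $B$.
\item There are a normal finitely generated subalgebra $B_0\subset B$ and $0\neq f\in B_0$ such that the morphism $\pi\colon Y\to Y_0=\Spec B_0$ is an isomorphism over $(Y_0)_f$, and is quasi-finite outside a closed subset of dimension at most one. The algebra $B_0$ can be chosen to contain any given finite subset of $B$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $q$ is an $\A^1$-bundle, $H^i(Y)=H^i(X)$, and $H^5(X)=0$ by Artin's theorem. If a smooth complete curve $\Gamma$ had a finite morphism to $Y$, then $X\times_Y\Gamma$ would be affine. But a $\Ga$-torsor over $\Gamma$ is the complement of a section with self-intersection zero in a ruled surface, so it is not affine. This proves (1).

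The preimage of a prime divisor $S\subset Y$ is a stable prime divisor $\ddiv(a)$ on $X$. The function $a(c\cdot x)/a(x)$ is a unit on $\Ga\times X$, so it does not depend on $c$. Hence $a\in B$, which gives (2).

The space $Y$ contains a dense affine open subset, and its complement has pure codimension one. By (2), this subset is $Y_f=\Spec B_f$ for some $f\in B$. In particular $\Frac B=k(Y)$. For $S=\ddiv(a)$ as above, $B_{(a)}$ is the valuation ring of $S$, so $\Frac(B/aB)=k(S)$. Choose finitely many elements of $B$, including $f$, which generate $B_f$ together with $1/f$, and which include two algebraically independent functions on each component of $\ddiv(f)$. Add the given finite subset. The normalization $B_0$ of the algebra so generated satisfies (3).
\end{proof}

For a given choice of $B_0$, we denote by $Y^\circ$ the quasi-finite locus of $\pi$, and regard it as an open subset of both $Y$ and $Y_0$. We put $E=Y\setminus Y^\circ$. It is a finite union of irreducible curves $E_1,\ldots,E_n$, and $\pi(E)$ is a finite set.

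\section{A variant of the Hartogs extension theorem}
A morphism from a punctured normal surface to an affine variety extends across the puncture. In this section we prove a statement of this kind for $Y$.

\begin{thm}\label{hartogs}
Let $S$ be a normal surface and $o\in S$ a closed point. Then every morphism $u\colon S\setminus\{o\}\to Y^\circ$ extends to a morphism $S\to Y$.
\end{thm}

After a blow-up, $u$ extends to a morphism into a compactification of $Y$, and so determines effective curves in the boundary components. The vanishing of $H^3(Y)$ will show that these curves are numerically cut out by a single divisor $G$ with complete support. The sign of $G$ then forces them to be zero.

\begin{proof}
We proceed in four steps.\medskip

\textbf{Step 1: a compactification.} By \cite{CLO}, $Y$ is open in a space $Y'$ which is proper over $Y_0$. We may assume that $Y'$ is normal and that $Y'\setminus Y$ is the support of an effective Cartier divisor. The morphism $Y'\to Y_0$ is an isomorphism over $Y^\circ$, so it is dominated by a blow-up of $Y_0$ with centre outside $Y^\circ$ \cite[I, 5.7.12]{RG}. We apply resolution of singularities and principalization for quasi-projective threefolds, which hold in every characteristic \cite{CP,Cut}. We obtain a smooth variety $V$ and proper morphisms
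\[
V\xrightarrow{\ \rho\ }Y'\longrightarrow Y_0 .
\]
Their composition $\mu$ is projective and is an isomorphism over $Y^\circ$, and $D=V\setminus Y^\circ$ is a divisor with simple normal crossings. Let $D_i$ be its components. The set $\Delta=\rho^{-1}(Y'\setminus Y)$ is a union of some of them. Each remaining component is complete, and $\rho$ maps it either to a point of $E$ or onto the closure of some $E_j$. In the latter case we call it \emph{ruled}.

We claim that the restriction map
\begin{equation}\label{eq:H4}
H^4(V)\longrightarrow\bigoplus_F H^4(F)
\end{equation}
is injective, where $F$ runs over the complete components of $D$. Indeed, the support of $R^b\mu_*\Ql$ has dimension at most one for $b\geq1$, and is finite for $b\geq3$. As $Y_0$ is an affine threefold, Artin's theorem gives $H^{4-b}(Y_0,R^b\mu_*\Ql)=0$ for $b\leq3$. So $H^4(V)$ embeds into $H^0(Y_0,R^4\mu_*\Ql)$, which is the target of \eqref{eq:H4} by proper base change.\medskip

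\textbf{Step 2: a numerical relation.} Shrink $S$ so that it is affine and smooth away from $o$. Then $\pi u$ extends to $S$. Hence there is a smooth surface $\widetilde S$, proper and birational over $S$ and isomorphic to it away from $o$, such that $u$ extends to $\tilde u\colon\widetilde S\to V$. The divisors $\tilde u^*D_i$ are supported on the fibre $\widetilde S_o$. Thus
\[
\beta_i=\tilde u_*\tilde u^*D_i
\]
is an effective one-cycle on $D_i$ with complete support.

For each $j$, choose a general point $y_j\in E_j$ and, in an \'etale chart of $Y$, a smooth surface which is transversal to $E_j$ at $y_j$ and meets $E$ nowhere else. The same construction, applied to this surface, gives cycles $\beta_{ji}$ on $D_i$. They are supported in $\rho^{-1}(y_j)$. In particular $\beta_{ji}=0$ unless $D_i$ is ruled.

Let $L=(L_i)\in\bigoplus_i\Pic(D_i)\otimes\Q$, and consider the class
\[
\cl(L)=\sum_i c_1(L_i)\cup\cl(D_i)\in H^4_D(V).
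\]
Its pull-back to $H^4_{\widetilde S_o}(\widetilde S)=\Ql$ is $\sum_iL_i\cdot\beta_i$, and likewise for the transversal surfaces. Its degree on a complete component $F$ is $\sum_iL_i\cdot F|_{D_i}$. Suppose that
\[
\sum_iL_i\cdot F|_{D_i}=0\ \text{ for all }F,\qquad \sum_iL_i\cdot\beta_{ji}=0\ \text{ for all }j.
\]
By the injectivity of \eqref{eq:H4}, the class $\cl(L)$ is the coboundary of some $\xi\in H^3(Y^\circ)$. By \eqref{eq:curves} and the second set of equations, the coboundary of $\xi$ in $H^4_E(Y)$ is zero. Since $H^3(Y)=0$, we get $\xi=0$, and therefore $\sum_iL_i\cdot\beta_i=0$.

By linear algebra, there are rational numbers $c_j$ and a $\Q$-divisor $G$, supported on the complete components of $D$, such that
\begin{equation}\label{eq:relation}
L_i\cdot\beta_i=L_i\cdot G|_{D_i}+\sum_jc_j\,L_i\cdot\beta_{ji}\qquad\text{for all $i$ and all }L_i\in\Pic(D_i).
\end{equation}
The last sum is zero when $D_i$ is not ruled.\medskip

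\textbf{Step 3: we have $G\leq0$.} Suppose that $G$ has a positive coefficient. Choose $0\neq g\in B_0$ vanishing at the images of all complete components of $D$. Let $\lambda>0$ be the largest number for which $R=\ddiv_V(g)-\lambda G$ is effective. Let $\mathcal S$ be the set of components of $\ddiv_V(g)$ which do not appear in $R$. It is nonempty, and consists of complete components of $D$.

Assume first that some member of $\mathcal S$ is ruled, and lies over $E_j$. For a general point $y\in E_j$, the fibre $\rho^{-1}(y)$ is a connected complete curve contained in the union of the ruled components. Let $\Gamma$ be a component of this fibre which lies on some $D_i\in\mathcal S$. As $y$ is general, $\Gamma$ is disjoint from the cycles $\beta_{j'i}$ for all $j'$, and lies in the support of neither $\beta_i$ nor $R$. Taking $L_i=\OO(\Gamma)$ in \eqref{eq:relation} gives $G\cdot\Gamma\geq0$. So $R\cdot\Gamma\leq0$, which means that $\Gamma$ does not meet $\Supp R$. Every ruled component meeting $\Gamma$ then belongs to $\mathcal S$. By connectedness, the whole fibre is disjoint from $\Supp R$. But $g$ vanishes at $y$, so a component of $\ddiv_Y(g)$ passes through $y$. Its strict transform meets $\rho^{-1}(y)$ and appears in $R$, a contradiction.

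Hence no member of $\mathcal S$ is ruled. For $D_i\in\mathcal S$ and $L_i$ ample, \eqref{eq:relation} gives
\[
L_i\cdot R|_{D_i}=-\lambda\,L_i\cdot\beta_i\leq0 .
\]
So $D_i$ does not meet $\Supp R$. It follows that the union of the members of $\mathcal S$ is open and closed in $\{g=0\}\subset V$. Its image in $Y_0$ is finite, and $\mu$ is proper with connected fibres. Thus the hypersurface $\{g=0\}\subset Y_0$ has an isolated point, which is absurd.\medskip

\textbf{Step 4: conclusion.} Let $D_i\subset\Delta$ be a component which meets $\Supp G$. If it were not contained in $\Supp G$, then for $L_i$ ample we would have $L_i\cdot G|_{D_i}<0\leq L_i\cdot\beta_i$, contrary to \eqref{eq:relation}. So if $\Supp G$ meets $\Delta$, then $\Delta$ has a complete connected component. The same is then true of $Y'\setminus Y$, because $\rho$ has connected fibres. This is ruled out by the exact sequence
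\[
0=H^0_c(Y')\longrightarrow H^0_c(Y'\setminus Y)\longrightarrow H^1_c(Y)=H^5(Y)^\vee=0 .
\]
Therefore $\Supp G$ is disjoint from $\Delta$, and \eqref{eq:relation} gives $\beta_i=0$ for all $D_i\subset\Delta$.

By the projection formula, $(\tilde u^*\Delta)^2=0$. The intersection form on the curves in $\widetilde S_o$ is negative definite, so $\tilde u^*\Delta=0$. In other words, $\rho\tilde u$ maps $\widetilde S$ into $Y$. As $Y$ contains no complete curve, this morphism contracts $\widetilde S_o$, and hence it factors through the normal surface $S$.
\end{proof}

We record two consequences.

\begin{cor}\label{genericallyaffine}
Let $g\in B$ be nonconstant. Then $g\colon Y\to\A^1$ is affine over a dense open subset of $\A^1$.
\end{cor}
\begin{proof}
Choose $B_0$ containing $g$. Suppose that $Y_0\setminus Y^\circ$ has an irreducible component of dimension one. Take a point of it which lies on no other component and not in $\pi(E)$, and a surface in $Y_0$ through this point which does not contain the component. Theorem \ref{hartogs}, applied to the normalization of the surface, shows that the point lies in $\pi(Y)=Y^\circ\cup\pi(E)$. This is a contradiction.

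Since $g(E)$ is finite, the generic fibre of $g\colon Y\to\A^1$ is an open subset of the normal affine surface $Y_0\times_{\A^1}\Spec k(g)$. By the above, its complement has no isolated points. It is affine by \ref{surfaces}(2), and affineness spreads out to an open subset of $\A^1$.
\end{proof}

\begin{cor}\label{criterion}
Let $Y\to Z$ be a morphism to an affine variety, and let $Z'\to Z$ be an \'etale morphism of affine varieties such that $Y^\flat=Y\times_ZZ'$ is integral. Let $\psi\colon Y^\flat\to W$ be a birational $Z'$-morphism to a normal affine variety. If every prime divisor of $W$ meets the image of the quasi-finite locus of $\psi$, then $\psi$ is an isomorphism.
\end{cor}
\begin{proof}
Let $O\subset Y^\flat$ be the part of the quasi-finite locus which lies over $Y^\circ$. It is identified with an open subset of $W$ whose complement has dimension at most one. Choose a compactification $\overline{Y}{}^\flat$ of $Y^\flat$ over $W$, and suppose that it has a closed point outside $Y^\flat$. Let $\Gamma$ be an irreducible curve through this point which meets $O$. By prime avoidance, there is an irreducible closed surface in $W$ which contains $\Gamma\cap O$ and has only finitely many points outside $O$. Let $S$ be its normalization.

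By Theorem \ref{hartogs}, the rational map $S\dashrightarrow Y$ is a morphism. Together with $S\to Z'$ it defines a $W$-morphism $S\to Y^\flat$. As $S$ is finite over $W$, its image is closed in $\overline{Y}{}^\flat$. This image contains $\Gamma$ and is contained in $Y^\flat$, a contradiction. So $\psi$ is proper. Since $Y^\flat$ contains no complete curve, $\psi$ is finite, and hence an isomorphism.
\end{proof}

\section{A fibration of the quotient by affine lines}
In this section we use the assumption that $X$ is not semi-rigid. We first construct an action on the ring $B$, and then describe the morphism defined by its invariants.

\begin{prop}\label{action}
There is a nonzero action of $\Ga$ on $B$.
\end{prop}
\begin{proof}
Let $\varepsilon\colon A\to A[s]$ be a nonzero action with $A^\varepsilon\neq B$. Both rings are algebraically closed in $A$ and have transcendence degree three, so there is an element $x\in A^\varepsilon\setminus B$.

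The torsor $q$ is trivial over $Y_f$. Thus $A_f=B_f[\tau]$, where the proper action translates $\tau$. Write $\tau=r/f^N$ with $r\in A$, and let $\deg$ be the degree in $\tau$. If $a\in A$ has degree at most $i$, then its coefficient of $\tau^i$ lies in $B$. Indeed, it is also the coefficient of $c^i$ in $a(\tau+c)\in A[c]$, and $A\cap B_f=B$.\medskip

\textbf{Step 1: leading forms.} Let $a$ run over $r$ and a finite set of generators of $B_0$, and put
\[
m=\max\Bigl\{\frac{\deg\varepsilon_j(a)-\deg a}{j}\ :\ j\geq1,\ \varepsilon_j(a)\neq0\Bigr\}.
\]
The set is nonempty because $\varepsilon$ is nonzero. We have $m\geq0$. Otherwise $A^\varepsilon$ would contain $B_0[x]$, which has transcendence degree four.

Give $s$ the degree $-m$. Then $\deg\varepsilon(r)=1$, and $\deg\varepsilon(b)=0$ for every nonzero $b\in B_0$. As $B\subset(B_0)_f$ and the degree is additive on products, the latter holds for every nonzero $b\in B$. We write leading forms in terms of the symbol $w=\tau^ms$; only powers $w^j$ with $mj\in\Z$ will occur. The part of degree zero of $\varepsilon(b)$ is a polynomial
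\[
\vartheta(b)=\sum_j\vartheta_j(b)\,w^j\in B[w].
\]
This defines a homomorphism $\vartheta\colon B\to B[w]$ with $\vartheta_0=\mathrm{id}$. The leading form of $\varepsilon(\tau)=\varepsilon(r)/\varepsilon(f)^N$ is $\tau\upsilon$, where $\upsilon\in B[w][1/\vartheta(f)]$ and $\upsilon(0)=1$. It follows that if $a\in A$ has leading term $b\tau^i$, then
\begin{equation}\label{eq:leading}
\varepsilon(a)\ \text{ has degree $i$ and leading form }\ \vartheta(b)\,\upsilon^i\,\tau^i .
\end{equation}
Let $b_*\tau^{e}$ be the leading term of $x$. Then $e>0$, and $\varepsilon(x)=x$ gives
\begin{equation}\label{eq:invariant}
\vartheta(b_*)\,\upsilon^{e}=b_* .
\end{equation}

\textbf{Step 2: we have $\upsilon=1$.} Write $m=m'/d$ with integers $m'\geq0$ and $d>0$. Let $\alpha\colon\A^1\times X\to X$ be the action given by $\varepsilon$, and identify $X_f$ with $Y_f\times\A^1$ by means of $\tau$. For a closed point $y\in Y_f$, define
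\[
\Psi_y\colon\Gm\times\A^1\longrightarrow X,\qquad \Psi_y(\sigma,w)=\alpha\bigl(\sigma^{m'}w,\,(y,\sigma^{-d})\bigr).
\]
As a map of $(y,\sigma,w)$, this is a quasi-finite morphism followed by $\alpha$. So the preimage of $q^{-1}(E)$ under it has dimension at most three. Fix a general $y$. Then $(q\Psi_y)^{-1}(E)$ is finite and $b_*(y)\neq0$.

The substitution $\tau=\sigma^{-d}$, $s=\sigma^{m'}w$ sends a monomial $\tau^is^j$ of degree $\delta$ to $\sigma^{-d\delta}w^j$. Hence for $b\in B$ the function $b\circ\Psi_y$ lies in $k[\sigma,w]$, and its restriction to $\sigma=0$ is $\vartheta(b)(y,w)$. So $\pi q\Psi_y$ extends to a morphism $\A^2\to Y_0$. It sends the origin to $y\in Y_f$. Therefore it sends all but finitely many points of the line $\sigma=0$ into $Y_f$, and all but finitely many points of $\A^2$ into $Y^\circ$. By Theorem \ref{hartogs}, $q\Psi_y$ extends to a morphism $\A^2\to Y$.

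The pull-back of the torsor $q$ to $\A^2$ is trivial, so this morphism lifts to $\Xi\colon\A^2\to X$. Where $\sigma\neq0$, the maps $\Psi_y$ and $\Xi$ differ by the action of a function $\eta\in k[\sigma^{\pm1},w]$. Thus
\[
\sigma^d(\tau\circ\Psi_y)=\sigma^d(\tau\circ\Xi)+\sigma^d\eta .
\]
At the generic point of the line $\sigma=0$, the left-hand side is regular with value $\upsilon(y,w)$, and $\tau\circ\Xi$ is regular. It follows that $\sigma^d\eta\in k[\sigma,w]$, and that $\upsilon(y,w)$ is a polynomial in $w$. By \eqref{eq:invariant} it divides a nonzero constant, so it equals $1$. As $y$ was general, $\upsilon=1$.\medskip

\textbf{Step 3: $\vartheta$ is a nonzero action.} Apply \eqref{eq:grouplaw} to $b\in B$, give $s'$ the degree $-m$ as well, and compare the parts of degree zero. By \eqref{eq:leading} and Step 2, we get
\[
\vartheta(b)(w+w')=\sum_j\vartheta(\vartheta_j(b))(w)\,w'^j .
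\]
So $\vartheta$ is an action. If it fixed all of $B$, then by \eqref{eq:leading} no leading form of an element of $\varepsilon(A)$ would involve $s$. This contradicts the definition of $m$.
\end{proof}

Let $C=B^\vartheta$. It has transcendence degree two. It is factorially closed in $B$, and hence in $A$. So $C$ is factorial, and $C=\Frac(C)\cap A$ is finitely generated by \ref{surfaces}(1). We put $Z=\Spec C$, and let $\phi\colon Y\to Z$ be the induced morphism.

\begin{prop}\label{fibration}
The morphism $\phi$ has the following properties.
\begin{enumerate}
\item There is $0\neq h\in C$ such that $Y_h\simeq Z_h\times\A^1$ over $Z_h$.
\item Every nonempty fibre has pure dimension one, and every irreducible curve in $Z$ is dominated by a divisor of $Y$.
\item $\phi$ is affine over the complement of a finite subset of $Z$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $h$ and $t$ with $B_h=C_h[t]$, and choose $B_0$ containing $C[t]$. Then $Y^\circ_h$ is an open subset of $\Spec B_h$, and $\OO(Y^\circ_h)=B_h$. As $B_h$ is factorial, the complement of this subset contains no divisor, so it does not dominate $Z$. The set $\phi(E)$ is finite. Replacing $h$ by a multiple, we obtain (1).

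Suppose that a prime divisor $\ddiv(a)$, with $a\in B$, does not dominate $Z$. Then $a$ divides a nonzero element of $C$. Hence $a\in C$ and $aB\cap C=aC$, so the divisor dominates a curve. Conversely, a prime element of $C$ remains prime in $B$, and its divisor on $Y$ dominates the corresponding curve. This proves (2).

For (3), apply Corollary \ref{genericallyaffine} to each member of a finite set of nonconstant generators of $C$. It shows that $\phi$ is affine outside a closed subset on which every generator takes finitely many values.
\end{proof}

\section{Local vanishing of the third cohomology}
We now study $\phi$ near a single fibre. The aim of this section is a lower bound for the number of components of the fibre.

\subsection{The tube around a fibre}\label{tube}
Fix a closed point $z\in Z$. Let $U$ be the spectrum of the henselization of $\OO_{Z,z}$, and put
\[
U^*=U\setminus\{z\},\qquad T=Y\times_ZU,\qquad T^*=T\setminus Y_z .
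\]
The scheme $U^*$ is regular of dimension one. As for any normal surface germ, $H^3(U^*)=\Ql$ and $H^i(U^*)=0$ for $i\geq4$. The algebraic space $T$ is regular and integral. Its generic fibre over $U$ is $\Spec K[t]$, where $K$ is the function field of $U$.

A prime divisor of $T$ is \emph{vertical} if it does not dominate $U$. By Proposition \ref{fibration}(2), its generic point then lies over a closed point of $U^*$. Let $\mathcal V$ be the vector space of vertical $\Q$-divisors on $T$, modulo pull-backs of $\Q$-divisors on $U^*$. We write $\RR^b=R^b\phi_*\Ql$.

\begin{lemma}\label{localvanishing}
We have $H^3(T)=0$.
\end{lemma}
\begin{proof}
By Proposition \ref{fibration}(1), the sheaves $\RR^b$ with $b\geq1$ are supported on the curve $h=0$. By Proposition \ref{fibration}(3) and Artin's theorem, those with $b\geq3$ have finite support. Since $Z$ is an affine surface, the groups $H^2(Z,\RR^2)$, $H^3(Z,\RR^1)$ and $H^4(Z,\RR^0)$ vanish. By the Leray spectral sequence, $H^3(Y)\to H^0(Z,\RR^3)$ is surjective. Hence $\RR^3=0$, and its stalk at $z$ is $H^3(T)$.
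\end{proof}

\begin{prop}\label{count}
The fibre $Y_z$ has at least $1+\dim\mathcal V$ irreducible components. In particular, it is nonempty.
\end{prop}
\begin{proof}
By Lemma \ref{localvanishing}, $H^3(T^*)$ embeds into $H^4_{Y_z}(T)=H^4_{Y_z}(Y)$. In view of \eqref{eq:curves}, it suffices to prove that
\begin{equation}\label{eq:count}
\dim H^3(T^*)\geq1+\dim\mathcal V .
\end{equation}

Let $\gamma$ be a closed point of $U^*$. Let $T_\gamma$ be the base change of $T$ to the strict henselization of $U^*$ at $\gamma$, and let $K_\gamma$ be the fraction field of this strict henselization. Then $T_\gamma$ is regular, and its generic fibre $\A^1_{K_\gamma}$ is dense. In particular it is connected. By purity, there is an exact sequence
\[
0\longrightarrow H^1(T_\gamma)\longrightarrow H^1(\A^1_{K_\gamma})\longrightarrow\bigoplus\Ql\longrightarrow H^2(T_\gamma),
\]
where the sum is over the components of the closed fibre and the last arrow is the cycle class map. The group $H^1(\A^1_{K_\gamma})=H^1(K_\gamma)$ is spanned by the Kummer class of a uniformizer. The image of this class is the pull-back of the divisor $\gamma$, which is nonzero by Proposition \ref{fibration}(2). So $H^1(T_\gamma)=0$, and a divisor supported on the closed fibre has zero class in $H^2(T_\gamma)$ exactly when it is a multiple of this pull-back.

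Thus on $U^*$ we have $\RR^0=\Ql$ and $\RR^b=0$ for $b\neq0,2$, while $\RR^2$ is supported at finitely many closed points. The Leray spectral sequence gives the exact sequence
\[
H^2(T^*)\to H^0(U^*,\RR^2)\xrightarrow{\ d_3\ }H^3(U^*)\to H^3(T^*)\to H^1(U^*,\RR^2)\to H^4(U^*)=0 .
\]
By the previous paragraph, cycle classes embed $\mathcal V\otimes\Ql$ into $H^0(U^*,\RR^2)$. These classes come from $H^2(T^*)$, so $\dim\ker d_3\geq\dim\mathcal V$.

The residue field of a closed point of $U^*$ is the fraction field of a strictly henselian discrete valuation ring. Its Galois group is an extension of $\Z_\ell$ by a group $P$ of order prime to $\ell$. For an $\ell$-adic representation $M$, the groups $H^0$ and $H^1$ are the kernel and cokernel of one endomorphism of $M^P$, so they have the same dimension. Therefore $\dim H^1(U^*,\RR^2)=\dim H^0(U^*,\RR^2)$, and
\[
\dim H^3(T^*)=(1-\rk d_3)+\dim H^0(U^*,\RR^2)=1+\dim\ker d_3 .
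\]
This proves \eqref{eq:count}.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{generalthm}}\label{proofmain}
We keep the point $z$ and the notation of \ref{tube}. Let $\Gamma_1,\ldots,\Gamma_\nu$ be the irreducible components of $Y_z$. On each $\Gamma_i$ choose a closed point $e_i$ at which the reduced fibre is smooth. We first turn Proposition \ref{count} into a rational function without vertical zeros or poles.

\begin{lemma}\label{function}
There is a connected affine \'etale neighborhood $(Z',z')$ of $z$ such that $Y^\flat=Y\times_ZZ'$ carries
\begin{enumerate}
\item pairwise disjoint prime divisors $\Sigma_1,\ldots,\Sigma_\nu$, finite over $Z'$, where $\Sigma_i$ meets the fibre over $z'$ only in $e_i$;
\item a rational function $F$ with $\ddiv(F)=\sum_in_i\Sigma_i$, where the integers $n_i$ are not all zero.
\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to construct these data on $T$, since they then descend to an \'etale neighborhood.

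In an \'etale chart of $Y$, take a smooth surface through $e_i$ which is transversal to $\Gamma_i$. It is quasi-finite over $Z$ at $e_i$. So its henselization $U_i$ at $e_i$ is a regular local scheme, finite and surjective over $U$. Since $T$ is separated over $U$, the image $\Sigma_i$ of $U_i$ in $T$ is a closed prime divisor. It is finite over $U$, and its only point over $z$ is $e_i$. The intersection of two of these divisors is finite over $U$ with empty closed fibre, so it is empty.

The generic point of $\Sigma_i$ is a closed point of $\Spec K[t]$. Let $P_i\in K[t]$ be its minimal polynomial. Then $\ddiv(P_i)=\Sigma_i+V_i$ with $V_i$ vertical. By Proposition \ref{count} we have $\nu>\dim\mathcal V$. Hence there are integers $n_i$, not all zero, such that $\sum_in_iV_i$ is the pull-back of a divisor on $U^*$.

The divisor class group of $U$ is torsion, as one sees by taking norms from the factorial scheme $U_1$. After multiplying the $n_i$ by a common factor, we may therefore assume that $\sum_in_iV_i=\ddiv(g)$ with $g\in K^*$. Now take $F=g^{-1}\prod_iP_i^{n_i}$.
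\end{proof}

\begin{proof}[Proof of Theorem \ref{generalthm}]
We have to show that $Y$ is affine, that is, that $\phi$ is an affine morphism. This can be checked \'etale-locally on $Z$. So it suffices to prove, for each $z$, that the space $Y^\flat$ of Lemma \ref{function} is affine.

The function $F$ is a nonconstant rational function of $t$ over $k(Z')$. Replacing it by $1/F$ if necessary, we may assume that it does not vanish at $t=\infty$. Its zeros and poles on $Y^\flat$ are disjoint, so it defines a morphism $Y^\flat\to\PP^1$. Let $\overline W$ be the normalization of $Z'\times\PP^1$ in $k(Y^\flat)$. We obtain a birational morphism
\[
\psi\colon Y^\flat\longrightarrow\overline W .
\]
Let $O$ be its quasi-finite locus, regarded also as an open subset of $\overline W$. The zero locus of $F$ on $Y^\flat$ is finite over $Z'$, so it lies in $O$.

We claim that
\begin{equation}\label{eq:zeros}
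\{F=0\}\subset\overline W\quad\text{is equal to}\quad\bigcup_{n_i>0}\psi(\Sigma_i)\subset O .
\end{equation}
Indeed, each component of the left-hand side is a surface which is finite over $Z'\times\{0\}$, so it dominates $Z'$. Its generic point is therefore a zero of $F$ on the generic fibre of $\overline W\to Z'$, which is the projective line with coordinate $t$. As $F$ does not vanish at infinity, this zero is the generic point of some $\Sigma_i$ with $n_i>0$. Finally, $\psi(\Sigma_i)$ is closed, because $\Sigma_i$ is finite over $Z'$.

Next we show that $F$ has no poles on $Y^\flat$. Suppose that $n_j<0$. Then $F$ is nonconstant on $\Gamma_j$. The closure of $\psi(\Gamma_j)$ is a complete curve over $z'$ which maps onto $\PP^1$. By \eqref{eq:zeros}, it passes through $\psi(e_i)$ for some $i$ with $n_i>0$. But $\psi$ is an isomorphism over a neighborhood of this point, so $e_i\in\Gamma_j$. This contradicts the choice of $e_i$.

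Thus $\psi$ maps $Y^\flat$ into the preimage $W\subset\overline W$ of $Z'\times\A^1$, which is a normal affine variety. Let $H\subset W$ be a prime divisor. If $H$ dominates $Z'$, then it meets $O$, because $F$ is a nonconstant polynomial in $t$ and so $W$ and $Y^\flat$ have the same generic fibre. Otherwise, the finite morphism $W\to Z'\times\A^1$ maps $H$ onto $\gamma\times\A^1$ for some curve $\gamma\subset Z'$. Then $H$ meets $\{F=0\}$, and by \eqref{eq:zeros} it again meets $O$. By Corollary \ref{criterion}, $Y^\flat\simeq W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $Y$ be the quotient of a proper action on $\A^4_k$. The variety $\A^4_{\bar k}$ satisfies the assumptions of Theorem \ref{generalthm}, so $Y_{\bar k}$ is affine. By descent $Y$ is affine, and hence the torsor $\A^4_k\to Y$ is trivial.
\end{proof}

This identifies proper actions with the threefolds that occur in the cancellation problem.

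\begin{cor}\label{classification}
Let $k$ be any field. Taking the quotient gives a bijection between conjugacy classes of proper actions of $\Ga$ on $\A^4_k$ and isomorphism classes of $k$-varieties $Y$ with $Y\times\A^1\simeq\A^4_k$. The ring of invariants of a proper action is smooth over $k$, and is generated by four elements.
\end{cor}
\begin{proof}
By Theorem \ref{mainthm}, a proper action is isomorphic to the action on the second factor of $Y\times\Ga$, so it is determined up to conjugacy by $Y$. Conversely, such an action is proper. The last assertion holds because $Y\simeq Y\times\{0\}$ is a smooth closed subvariety of $\A^4_k$.
\end{proof}

\section{Proper actions which are not translations, and other examples}\label{examples}
We finish with examples which show the limits of the two theorems, and with an application to a variety which is not acyclic.

\subsection{Trivial actions which are not translations}\label{translations}
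Let $\chr k=p>0$, and consider the threefold
\[
Y=\{x^2y+z^{p^2}+t+t^{(p+1)p}=0\}\subset\A^4 .
\]
Asanuma \cite{Asa} proved that $Y\times\A^1\simeq\A^4$, and Gupta \cite{Gup} proved that $Y\not\simeq\A^3$. The corresponding action on $\A^4$ is proper and is not a translation.

\subsection{The third cohomology and the dimension}\label{sl2}
The group of upper unitriangular matrices acts properly on $\SL_2$ by right multiplication, with quotient $\A^2\setminus\{0\}$. So the induced action on $X=\SL_2\times\A^1$ is proper and not trivial. This fourfold satisfies all assumptions of Theorem \ref{generalthm} except that $H^3(X)=\Ql$.

Winkelmann's action \cite{Win} on $\A^5$ is
\[
c\cdot(x,y,u,v,w)=\bigl(x,\ y,\ u+cx,\ v+cy,\ w+c(1+xv-yu)\bigr),
\]
and makes sense over any field. It is proper, because the invariants $x$, $y$ and $1+xv-yu$ generate the unit ideal. It is not trivial, because it restricts to the above action on the stable subvariety $\{w=1+xv-yu=0\}\simeq\SL_2$. So Theorem \ref{mainthm} fails in dimension five in every characteristic.

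\subsection{Free actions in positive characteristic}
Let $\chr k=p>0$. The formula
\[
c\cdot(x,y,z)=\bigl(x,\ y+x^{p-1}c^p-c,\ z+xc\bigr)
\]
defines a free action on $\A^3$ which preserves the surface $xy=z^p-z$. The quotient of this surface is the affine line with $p$ origins, which is not separated. So the action is not trivial, and neither is its product with $\A^1$. Thus properness cannot be weakened to freeness in Theorem \ref{mainthm} in positive characteristic, just as in characteristic zero \cite{Win}.

\begin{prop}
The smooth affine quadric $Q=\{x_1y_1+x_2y_2=z(z+1)\}\subset\A^5$ has no proper action of $\Ga$.
\end{prop}
\begin{proof}
The element $x_1$ is prime in $\OO(Q)$ and $Q_{x_1}\simeq\Gm\times\A^3$, so $\OO(Q)$ is factorial. A smooth affine quadric of this form has the cohomology of a four-sphere, so $H^3(Q)=0$ and $H^4(Q)\neq0$. The action $(y_1,y_2)\mapsto(y_1+cx_2,\,y_2-cx_1)$, and the one obtained from it by exchanging $x_i$ with $y_i$, have different rings of invariants. So Theorem \ref{generalthm} applies to $Q$. A proper action would give $Q\simeq Y\times\A^1$ with $Y$ an affine threefold, and then $H^4(Q)=0$ by Artin's theorem.
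\end{proof}

\end{document}
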